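\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[english]{babel}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
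\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Hydrodynamic limit and Gaussian fluctuations for arbitrary reaction networks on the lattice, in all space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random walks on the discrete torus which react on site according to an arbitrary finite reaction network, with a number of particles per site of order one. In every dimension, we prove that the density converges to the classical solution of the reaction-diffusion system as long as this solution exists, and that the non-equilibrium fluctuations converge to the linear noise approximation. No detailed balance, conservation law, damping or bound on the order of the reactions is assumed. An $L^\infty$-estimate for the mesoscopic density is combined with a duality argument to give an inequality of Poincar\'e type for the law of the process, from which the Boltzmann--Gibbs principle follows.
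\end{abstract}

\tableofcontents
\bigskip

\section{Introduction}\label{sec:intro}

\subsection{Reaction networks on the lattice}\label{subsec:model}

Let $A_1,\dots,A_q$ be chemical species, subject to finitely many reactions
\begin{equation}\label{network}
\alpha_{r1}A_1+\dots+\alpha_{rq}A_q\longrightarrow\beta_{r1}A_1+\dots+\beta_{rq}A_q,
\end{equation}
where $\alpha_r,\beta_r\in\N^q$ and $\N=\{0,1,\dots\}$. The particles live on the grid $\T_N^d=(N^{-1}\Z/\Z)^d$ of the torus $\T^d$, $d\geq1$. A configuration is a map $\eta\colon\T_N^d\to\N^q$. A particle of species $i$ jumps to each of the $2d$ neighbouring sites at rate $\kappa_iN^2$, with $\kappa_i>0$. The reaction $r$ takes place at the site $x$ at rate $c_r(\eta(x))$, and adds $\nu_r:=\beta_r-\alpha_r$ to $\eta(x)$. The generator is thus the sum of
\begin{align}
\LL_0G(\eta)&=\sum_{i,x}\sum_{y\sim x}\kappa_iN^2\eta_i(x)\left[G(\eta-\delta_{i,x}+\delta_{i,y})-G(\eta)\right],\label{L0}\\
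\LL_1G(\eta)&=\sum_{r,x}c_r(\eta(x))\left[G(\eta+\nu_r\delta_x)-G(\eta)\right],\label{L1}
\end{align}
where $\delta_{i,x}=e_i\delta_x$ stands for one particle of species $i$ at $x$. The associated forward equation is known as the reaction-diffusion master equation, \cite{NP77,vK81}. The main example is mass action,
\begin{equation}\label{massaction}
c_r(n)=k_r\prod_{i=1}^q n_i(n_i-1)\cdots(n_i-\alpha_{ri}+1),\qquad k_r>0,
\end{equation}
but we only assume that, with $|n|=\sum_i|n_i|$,
\begin{equation}\label{hyp}
0\leq c_r(n)\leq C_0e^{C_0|n|},\qquad c_r(n)=0\ \text{ if }\ n+\nu_r\notin\N^q.
\end{equation}
We say that $g\colon\N^q\to\R$ has \emph{exponential growth} if $|g(n)|\leq Ce^{C|n|}$ for some $C$. Its Poisson average
\begin{equation}\label{hatg}
\widehat g(m)=e^{-(m_1+\dots+m_q)}\sum_{n\in\N^q}\frac{m^n}{n!}g(n)
\end{equation}
is then an entire function, and $\partial_i\widehat g=\widehat{\partial_i^+g}$, where $\partial_i^+g(n)=g(n+e_i)-g(n)$. The expected macroscopic equation is
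\begin{equation}\label{RD}
\partial_t\rho_i-\kappa_i\Delta\rho_i=f_i(\rho)\quad\text{in }\T^d,\qquad f:=\widehat F,\qquad F:=\sum_r\nu_rc_r.
\end{equation}
In the case \eqref{massaction}, we have $f(m)=\sum_rk_r\nu_rm^{\alpha_r}$.

\subsection{Notion of solution}\label{subsec:solution}

We fix $\rho_0\in C^\infty(\T^d;\R_+^q)$. By \eqref{hyp}, $f_i(m)\geq0$ when $m\in\R_+^q$ and $m_i=0$. Consequently \eqref{RD} has a unique maximal smooth solution $(\rho_t)_{0\leq t<T^*}$ issued from $\rho_0$, and this solution is non-negative. The life span $T^*$ may be finite. The particle system may also explode, as it does for $2A_1\to3A_1$.

\begin{definition}[Particle system up to explosion]\label{def:process}
We denote by $(\eta^N_t)$ the minimal Markov chain with generator $\LL_0+\LL_1$ whose initial occupation numbers are independent Poisson variables with means $\rho_{0,i}(x)$. Its explosion time is $\zeta_N$, and we set $\eta_t^N=0$ for $t\geq\zeta_N$.
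\end{definition}

Notations: a time $T<T^*$ is fixed. The constants $C,c>0$ may depend on $d$, on the network, on the $\kappa_i$, on $\rho_0$ and on $T$, but not on $N$, which is always assumed to be large. We write $A\preceq B$ if $A\leq C_\eps N^\eps B$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. The norms $\|\cdot\|_p$ are taken with respect to the counting measure on sites and species. We set
\[
\nabla_N\varphi(x)=\big(N(\varphi(y)-\varphi(x))\big)_{y\sim x}\in\R^{2d},\qquad
\Delta_N\varphi(x)=N^2\sum_{y\sim x}(\varphi(y)-\varphi(x)).
\]
With $\kappa=\mathrm{diag}(\kappa_i)$, the semigroup $P_s=e^{s\kappa\Delta_N}$ acts on the component $i$ by convolution with a symmetric probability kernel $p^i_s$. We also set $J=1\vee\max_r|\nu_r|$ and
\begin{equation}\label{parameters}
h=N^{-1/10},\qquad\theta=N^{-1/40},\qquad\pi_N(s)=(1+N^2s)^{-d/2}.
\end{equation}

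\paragraph{The truncated process.} Let $M=\lceil\ln N/\sqrt{\ln\ln N}\rceil$. This level is chosen so that
\begin{equation}\label{levelM}
\frac{M}{\ln N}\to0,\qquad\frac{M\ln M}{\ln N}\to+\infty.
\end{equation}
For $g$ with exponential growth, let $g^N(n)=g(n)\mathbf 1_{|n|\leq M}$. By \eqref{levelM}, we have $\|g^N\|_\infty\preceq1$. On bounded sets, the function $\widehat{g^N}-\widehat g$ and its first derivatives are $O(C^M/(M-1)!)$, and so are negligible.

We denote by $(\eta_t)$ the chain obtained when $c_r$ is replaced by $c_r^N$, by $\LL=\LL_0+\LL_1^N$ its generator and by $(\F_t)$ its filtration. The symbols $\PP,\E$ refer to the Poisson initial law. The symbols $\PP_{t,\eta},\E_{t,\eta}$ refer to the chain started from $\eta$ at time $t$, and $\E_\eta=\E_{0,\eta}$. Let
\begin{equation}\label{Lambda}
\Lambda=1+\sum_r\|c_r^N\|_\infty\preceq1.
\end{equation}
The number of reactions in $[0,T]$ is dominated by a Poisson variable of mean $N^d\Lambda T$. Therefore the truncated chain does not explode, $\E\|\eta_t\|_1^2\preceq N^{2d}$, and Dynkin's formula applies to all functions growing at most exponentially in $\|\eta\|_1$. We couple the two chains so that $\eta^N_t=\eta_t$ up to the stopping time
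\begin{equation}\label{sigma}
\sigma_N=\inf\left\{t\geq0;\ \max_x|\eta_t(x)|>M\right\}.
\end{equation}
In particular $\zeta_N\geq\sigma_N$.

\subsection{Main results}\label{subsec:main}

\begin{theorem}[Hydrodynamic limit]\label{th:LLN}
Assume \eqref{hyp}, and let $d\geq1$ and $T<T^*$.
\begin{enumerate}
\item Outside an event of negligible probability, we have $\zeta_N>T$ and
\begin{equation}\label{LLNsup}
\sup_{0\leq t\leq T}\|P_h\eta^N_t-\rho_t\|_\infty\leq CN^{-1/40}.
\end{equation}
\item Let $g$ have exponential growth, and let $\varphi\in C^\infty(\T^d)$, $t\in[0,T]$ and $\gamma<\min(d/2,2)$. Then
\begin{equation}\label{LLNlocal}
N^{\gamma}\Bigg|\frac1{N^d}\sum_{x\in\T_N^d}\varphi(x)g(\eta^N_t(x))-\int_{\T^d}\varphi\,\widehat g(\rho_t)\,dx\Bigg|\to0\quad\text{in probability.}
\end{equation}
\end{enumerate}
\end{theorem}

Let $Y_0$ and $(\mathcal M_t)$ be independent and centred Gaussian, with values in the $\R^q$-valued distributions on $\T^d$. We require $\mathcal M$ to be continuous with independent increments, and
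\begin{align}
\E\dual{Y_0}{\varphi}^2&=\int_{\T^d}\sum_i\rho_{0,i}\varphi_i^2\,dx,\label{covY0}\\
\E\dual{\mathcal M_t}{\varphi}^2&=\int_0^t\int_{\T^d}\Big[2\sum_i\kappa_i\rho_{s,i}|\nabla\varphi_i|^2+\sum_r\widehat{c_r}(\rho_s)(\nu_r\cdot\varphi)^2\Big]dx\,ds.\label{covM}
\end{align}
The \emph{linear noise approximation} is the solution $Y$ of
\begin{equation}\label{LNA}
Y_t=Y_0+\int_0^t\mathcal A_sY_s\,ds+\mathcal M_t,\qquad\mathcal A_s:=\kappa\Delta+f'(\rho_s).
\end{equation}

\begin{theorem}[Non-equilibrium fluctuations]\label{th:CLT}
Assume \eqref{hyp}, and let $d\geq1$ and $T<T^*$. The mean $\rho^N_t:=\E\eta_t$ of the truncated process satisfies
\begin{equation}\label{bias}
\sup_{0\leq t\leq T}\|\rho^N_t-\rho_t\|_\infty\preceq N^{-\min(d,2)}.
\end{equation}
The fluctuation field
\begin{equation}\label{defY}
\dual{Y^N_t}{\varphi}=\frac1{N^{d/2}}\sum_{x\in\T_N^d}\varphi(x)\cdot\left(\eta^N_t(x)-\rho_t^N(x)\right)
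\end{equation}
converges in law to $Y$ in the Skorokhod space $D([0,T];H^{-d-7}(\T^d;\R^q))$. If $d\leq3$, the same is true with $\rho_t$ instead of $\rho_t^N$ in \eqref{defY}.
\end{theorem}

\begin{remark}[Optimality and range of times]
Even without reactions, $\rho_t^N=P_t\rho_0$ differs from $\rho_t$ at the order $N^{-2}$. The centring by $\rho_t$ is therefore restricted to $d\leq3$, and the exponent $\min(d/2,2)$ in Theorem~\ref{th:LLN} cannot be improved. No effort has been made on the exponent in \eqref{LLNsup}. We make no statement at or after the time $T^*$. When $T^*=+\infty$, both theorems hold on all bounded intervals. On the global solvability of reaction-diffusion systems (with Neumann conditions), see \cite{FMT20} for quadratic systems with control of mass, and \cite{Pie10} for triangular systems such as the Brusselator.
\end{remark}

For a well-mixed reactor, the law of large numbers and the central limit theorem hold for any network, on the life span of the rate equation. This is Kurtz's theorem, \cite{Kur71}, \cite[Chapter~11]{EK86}. Theorems~\ref{th:LLN} and \ref{th:CLT} give its spatial counterpart. The first spatial results, by Arnold and Theodosopulu \cite{AT80} and Kotelenez \cite{Kot88}, require the number of particles per site to diverge with $N$.\medskip

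With a number of particles per site of order one, Boldrighini, De Masi, Pellegrinotti and Presutti \cite{BDMPP87} obtained the hydrodynamic limit for one species, with polynomial rates and a dominant death term. The corresponding fluctuations are analysed in dimension one in \cite{BDMP92}; see also \cite{DMP91}, and \cite{Blo94} for a scalar quadratic model. Mourragui \cite{Mou96} applied the relative entropy method to one species, and Perrut \cite{Per00} treated a particular model with two species. For reversible networks, an approach by gradient structures is explored in \cite{MSW22}. To our knowledge, neither limit theorem was known for general networks, in any dimension. Two obstacles are that autocatalytic reactions, like $2A_1+A_2\to3A_1$, provide no damping in the equations for the moments, and that superlinear rates have no exponential moment under a Poisson law.\medskip

These obstacles are absent when the occupation numbers are bounded. For such models we refer to \cite{DMFL86,DN94}, and to \cite{JM18,GJMM22} for the study of fluctuations by relative entropy in low dimension. Particles which react at a fixed macroscopic distance lead to non-local equations, see \cite{LLN20,HIMS22}.\medskip

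Our proof starts from the fact that the particles are almost free during a short time $h$, and follows the mesoscopic density $P_h\eta_t$ in the supremum norm. This way of organizing the evolution is due to De Masi, Presutti and their co-authors, \cite{DMP91}. The main new step is Theorem~\ref{th:variance}, which bounds the variance of an observable by its sensitivity to the addition of one particle, with a loss of a factor $\ln N$ only. It is proved by differentiating the backward Kolmogorov equation, as in the semigroup method of Bakry and \'Emery \cite{BE85}. Along the trajectory, the derivative solves a linear backward stochastic equation. Equations of this kind were used as dual problems for stochastic reaction-diffusion systems by Leocata and Vovelle \cite{LV24}. Here the coefficients of the dual equation are not bounded uniformly in $N$, and the equation couples different configurations. We close the estimate by an iteration over a nested family of sets of configurations. The Boltzmann--Gibbs principle of Brox and Rost \cite{BR84} then follows by an argument in which the dimension plays no role.\medskip

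The paper is organized as follows. Section~\ref{subsec:martingale} records the martingale decomposition behind \eqref{LNA}. Section~\ref{sec:short} contains the short-time estimates, Section~\ref{sec:Linfty} the $L^\infty$-estimate and Section~\ref{sec:duality} the variance estimate. The proofs of the main theorems are completed in Section~\ref{sec:limit}. The classical results that we use are stated in Appendix~\ref{sec:app}.

\subsection{Martingale decomposition}\label{subsec:martingale}

By Dynkin's formula, the process
\begin{equation}\label{defN}
\mathcal N_t=\eta_t-\eta_0-\int_0^t\left(\kappa\Delta_N\eta_s+F^N(\eta_s)\right)ds
\end{equation}
is a martingale. Given $\varphi\colon\T_N^d\to\R^q$, the martingale $\sum_x\varphi(x)\cdot\mathcal N_t(x)$ has jumps bounded by $C\|\varphi\|_\infty$. Its predictable quadratic variation is $\int_0^tQ(\varphi,\eta_s)ds$, where
\begin{equation}\label{defQ}
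Q(\varphi,\eta)=\sum_{i,x}\kappa_i\eta_i(x)|\nabla_N\varphi_i(x)|^2+\sum_{r,x}c_r^N(\eta(x))(\nu_r\cdot\varphi(x))^2.
\end{equation}
To obtain \eqref{RD} and \eqref{covM}, we have to replace the functions of $\eta_s(x)$ in \eqref{defN}--\eqref{defQ} by their Poisson averages. To obtain the drift in \eqref{LNA}, we have to replace the fluctuations of $F^N(\eta_s)$ by those of $f'(\rho_s)\eta_s$. These are the objects of Propositions~\ref{prop:mean} and \ref{prop:BG}.

\section{Short-time estimates}\label{sec:short}

For a function $G$ of the configuration, let
\[
\D_{i,x}G(\eta)=G(\eta+\delta_{i,x})-G(\eta).
\]
If $\eta+\nu_r\delta_x$ is a configuration, it can be reached from $\eta$ by adding or removing one particle at a time. This gives
\begin{equation}\label{telescope}
G(\eta+\nu_r\delta_x)-G(\eta)=\sum_{i=1}^q\sgn(\nu_{ri})\sum_{l=1}^{|\nu_{ri}|}\D_{i,x}G(\eta^{i,l}),
\end{equation}
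where each configuration $\eta^{i,l}$ differs from $\eta$ by at most $J$ particles.

Let $S_sg(x,\eta)$ be the expectation of $g(\eta_s(x))$ for the dynamics \emph{without reactions} started from $\eta$. In this dynamics the particles are independent, and an additional particle of species $i$ placed at $y$ is found at $x$ with probability $p_s^i(x-y)$. Hence
\begin{equation}\label{free}
\partial_sS_sg=\LL_0S_sg,\qquad\D_{i,y}S_sg(x,\eta)=p_s^i(x-y)\,S_s\partial_i^+g(x,\eta).
\end{equation}

\begin{lemma}[Local Poisson approximation]\label{lem:Poisson}
For all bounded $g$, all $\eta$ and all $x$,
\begin{equation}\label{onestep}
\left|\E_\eta\, g(\eta_h(x))-\widehat g(P_h\eta(x))\right|\leq C\Lambda h\,\|g\|_\infty\left(1+\|P_h\eta\|_\infty\right).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Poisson}]
By \eqref{telescope} and \eqref{free}, we have $|\LL_1^NS_sg|\leq C\Lambda\|g\|_\infty$. Dynkin's formula for $s\mapsto S_{h-s}g(x,\eta_s)$ then gives
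\[
|\E_\eta\, g(\eta_h(x))-S_hg(x,\eta)|\leq C\Lambda h\|g\|_\infty.
\]
Without reactions, the $q$ components of $\eta_h(x)$ are independent. Each of them is a sum of independent Bernoulli variables, whose parameters are at most $C\pi_N(h)$ by \eqref{heat1}. Le Cam's inequality \eqref{LeCam} shows that
\[
|S_hg(x,\eta)-\widehat g(P_h\eta(x))|\leq C\|g\|_\infty\pi_N(h)\|P_h\eta\|_\infty.
\]
Since $\pi_N(h)\leq N^{-19d/20}\leq h$, the result follows.
\end{proof}

\begin{lemma}[Exponential moments]\label{lem:exp}
For all $\lambda\geq0$, $\eta$ and $x$,
\begin{equation}\label{expmoment}
\E_\eta\, e^{\lambda|\eta_h(x)|}\leq\exp\left(Ce^{J\lambda}(1+\|P_h\eta\|_\infty)\right),\qquad
\sup_{0\leq s\leq h}\E\, e^{\lambda|\eta_s(x)|}\leq\exp\left(Ce^{J\lambda}\right).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
For $g(n)=e^{\lambda|n|}$, we have
\[
S_sg(x,\eta)=\prod_{i,y}\left(1+(e^\lambda-1)p_s^i(x-y)\right)^{\eta_i(y)}.
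\]
Let $\bar p=\max_ip_s^i(x-y)\in[0,1]$. A reaction at $y$ multiplies this product by at most $(1+(e^\lambda-1)\bar p)^J$, which is at most $1+e^{J\lambda}\bar p$ by convexity in $\bar p$. Summing over $y$, we get $\LL_1^NS_sg\leq q\Lambda e^{J\lambda}S_sg$. As $q\Lambda h\leq1$, Dynkin's formula and Gronwall's lemma give
\[
\E_\eta\, e^{\lambda|\eta_s(x)|}\leq\exp(e^{J\lambda})\,S_sg(x,\eta),\qquad0\leq s\leq h.
\]
Finally, $S_sg(x,\eta)\leq\exp(e^\lambda|P_s\eta(x)|)$, while $\E\, S_sg(x,\eta_0)=\exp((e^\lambda-1)|P_s\rho_0(x)|)$.
\end{proof}

\section{\texorpdfstring{$L^\infty$}{L-infinity}-estimates}\label{sec:Linfty}

\subsection{Estimate of the mesoscopic density}

Let $B=\max_i\sup_{[0,T]\times\T^d}\rho_i$. Let $L$ be a Lipschitz constant of $f$ on $[0,B+1]^q$ for the maximum norm. We define the sets of good configurations
\begin{equation}\label{good}
\GG_t(\eps)=\left\{\eta;\ \|P_h\eta-\rho_t\|_\infty\leq\eps e^{Lt}\right\}.
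\end{equation}
Since $\|p_h^i\|_\infty\leq CN^{-19/20}$, they have the following stability property:
\begin{equation}\label{kick}
\eta\in\GG_t(\eps),\quad\|\eta'-\eta\|_1\leq J+1\quad\Longrightarrow\quad\eta'\in\GG_t(\eps+\theta).
\end{equation}
In Section~\ref{sec:duality} the next estimate will be used a large number of times in succession. It is therefore important that the tolerance $\eps$ is only increased by an additive term.

\begin{proposition}[$L^\infty$-estimate]\label{prop:Linfty}
Let $t\in[0,T]$, $0\leq\eps\leq\frac12e^{-LT}$ and $\eta\in\GG_t(\eps)$. Then
\begin{equation}\label{staygood}
\PP_{t,\eta}\big(\eta_s\in\GG_s(\eps+\theta)\text{ for all }s\in[t,T]\big)\geq1-e^{-1/\theta}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:Linfty}]
Let $\tau=T\wedge\inf\{s\geq t;\ \|P_h\eta_s-\rho_s\|_\infty\geq1\}$. Let $\mathcal N$ be the martingale \eqref{defN}, started at time $t$, and let $\mu_s=P_{h/2}\mathcal N_s$. By variation of constants,
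\begin{equation}\label{mild}
P_h\eta_s=P_{s-t}P_h\eta+\int_t^sP_{s-v+h}F^N(\eta_v)\,dv+P_{h/2}\mu_s+\int_t^s\kappa\Delta_NP_{s-v+h/2}\,\mu_v\,dv.
\end{equation}

\paragraph{Bound on the martingale term.} For $v<\tau$, we have $\|\eta_v\|_1=\|P_h\eta_v\|_1\leq CN^d$. By \eqref{defQ}, \eqref{heat1} and \eqref{heat2}, each coordinate of $\mu$ has jumps bounded by $CN^{-19/20}$, and its predictable quadratic variation at time $\tau$ is at most
\[
CN^dh^{-1}\pi_N(h)^2+C\Lambda\pi_N(h)\leq CN^{-4/5}.
\]
The exponential inequality \eqref{Freedman} shows that $\sup_{v\leq\tau}\|\mu_v\|_\infty\leq N^{-1/4}$, outside an event of probability at most $CN^d\exp(-cN^{3/10})$. By \eqref{heat2}, the last two terms of \eqref{mild} are then bounded by $Ch^{-1}N^{-1/4}\leq h$, for $s\leq\tau$.

\paragraph{Replacement of the reaction term.} Let $s'=(s-h)\vee t$. The first integral in \eqref{mild} is equal to
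\[
\int_t^{s'}P_{s-v}F^N(\eta_{v+h})\,dv+O(\Lambda h).
\]
We set
\[
\xi_v=F^N(\eta_{v+h})-\E_{t,\eta}\left[F^N(\eta_{v+h})\,\middle|\,\F_v\right],\qquad I_s=\int_t^{s'}P_{s-v}\xi_v\,dv.
\]
By Lemma~\ref{lem:Poisson}, the conditional expectation is $f(P_h\eta_v)+O(\Lambda^2h)$ when $v<\tau$.

Fix $s$. Each coordinate $I$ of $I_s$ is the average over $a\in[0,h]$ of the same coordinate of
\[
\sum_{v\in(t+a+h\N)\cap[t,s']}hP_{s-v}\xi_v.
\]
For fixed $a$, this is a sum of at most $C/h$ martingale differences, each bounded by $C\Lambda h$. The inequalities of Jensen and Azuma--Hoeffding give $\E_{t,\eta}\,e^{\lambda I}\leq\exp(C\lambda^2\Lambda^2h)$ for all $\lambda\in\R$, whence
\[
\PP_{t,\eta}\left(|I|>h^{1/3}\right)\leq2\exp\left(-c\Lambda^{-2}N^{1/30}\right).
\]
The map $s\mapsto I_s$ is Lipschitz with constant $CN^2\Lambda$. Using a grid of mesh $N^{-3}$, we obtain $\sup_s\|I_s\|_\infty\leq2h^{1/3}$, outside an event of probability at most $CN^{d+3}\exp(-c\Lambda^{-2}N^{1/30})$.

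\paragraph{Conclusion.} By \eqref{parameters} and \eqref{Lambda}, the two exceptional events have total probability at most $e^{-1/\theta}$. Outside these events we have, for $t\leq s\leq\tau$,
\[
P_h\eta_s=P_{s-t}P_h\eta+\int_t^sP_{s-v}f(P_h\eta_v)\,dv+O(h^{1/3}).
\]
Since $\rho$ is smooth, its restriction to the grid satisfies
\begin{equation}\label{mildrho}
\rho_s=P_{s-t}\rho_t+\int_t^sP_{s-v}f(\rho_v)\,dv+O(N^{-2}).
\end{equation}
The operators $P_s$ are contractions for $\|\cdot\|_\infty$, so Gronwall's lemma yields
\[
\|P_h\eta_s-\rho_s\|_\infty\leq e^{L(s-t)}\left(\eps e^{Lt}+Ch^{1/3}\right)\leq(\eps+\theta)e^{Ls}<1,\qquad t\leq s\leq\tau.
\]
By right-continuity, $\tau=T$, and \eqref{staygood} is proved.
\end{proof}

\subsection{Removal of the truncation}\label{subsec:removal}

We now start from the Poisson law. We have $\|P_h\rho_0-\rho_0\|_\infty\leq Ch$. Each coordinate of $P_h(\eta_0-\rho_0)$ is the value at time $1$ of a linear combination of compensated Poisson processes, whose jumps and predictable quadratic variation are at most $CN^{-19/20}$. By \eqref{Freedman}, $\eta_0\in\GG_0(\theta)$ with probability at least $1-e^{-1/\theta}$. Proposition~\ref{prop:Linfty} then gives
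\begin{equation}\label{Omega}
\PP(\Omega_N^c)\leq2e^{-1/\theta},\qquad\Omega_N:=\left\{\eta_t\in\GG_t(2\theta)\text{ for all }t\in[0,T]\right\}.
\end{equation}
For $t\geq h$, we bound $\mathbf 1_{\Omega_N}$ by the indicator of $\{\eta_{t-h}\in\GG_{t-h}(2\theta)\}$ and use the Markov property at time $t-h$. Lemma~\ref{lem:exp} then shows that
\begin{equation}\label{moments}
\E\left[e^{\lambda|\eta_t(x)|}\mathbf 1_{\Omega_N}\right]\leq\exp\left(Ce^{J\lambda}\right),\qquad\lambda\geq0,\ t\in[0,T],\ x\in\T_N^d.
\end{equation}
With the choice $e^{J\lambda}=M$, we obtain
\begin{equation}\label{tail}
\PP(|\eta_t(x)|>M-J)\leq2e^{-1/\theta}+\exp\left(CM-J^{-1}(M-J)\ln M\right),
\end{equation}
which is negligible by \eqref{levelM}.

Before $\sigma_N$, the total jump rate is at most $N^{d+3}$. Moreover, a transition at time $\sigma_N$ starts from a configuration with $|\eta(x)|>M-J$ at some site. Hence
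\[
\PP(\sigma_N\leq T)\leq\sum_x\PP(|\eta_0(x)|>M)+N^{d+3}\int_0^T\sum_x\PP(|\eta_t(x)|>M-J)\,dt,
\]
and $\PP(\sigma_N\leq T)$ is negligible. Together with \eqref{Omega}, this proves the first part of Theorem~\ref{th:LLN}. It also shows that the remaining statements need only be proved for the truncated process.

\section{A variance estimate by duality}\label{sec:duality}

\begin{theorem}[Variance estimate]\label{th:variance}
Let $K\geq1$, $t\in[0,T]$ and $\omega\colon\T_N^d\to[N^{-K},+\infty)$. Let $G$ be a function such that, for all $i$ and $x$,
\begin{equation}\label{hypG}
|\D_{i,x}G(\eta)|\leq N^K\ \text{ for all }\eta,\qquad|\D_{i,x}G(\eta)|\leq\omega(x)\ \text{ for all }\eta\in\GG_t(\sqrt\theta).
\end{equation}
Then, for $N\geq N_0(K)$,
\begin{equation}\label{variance}
\Var G(\eta_t)\leq C\ln N\,\|\omega\|_2^2.
\end{equation}
\end{theorem}

\begin{remark}\label{rk:Poincare}
If $|\D_{i,x}G|\leq\omega(x)$ for all configurations, then \eqref{variance} holds with no restriction on $\omega\geq0$. Indeed, by homogeneity we can assume $\|\omega\|_2=1$, and apply the theorem with $K=d$ and with $\omega+N^{-d}$ in place of $\omega$.
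\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:variance}]
We proceed in five steps.

\paragraph{Step 1. The dual equation.} For $s\in[0,t]$, let
\[
u_s(\eta)=\E_{s,\eta}\,G(\eta_t),\qquad w^i_s(x,\eta)=\D_{i,x}u_s(\eta).
\]
These functions grow at most linearly in $\|\eta\|_1$, and $(\partial_s+\LL)u_s=0$. An additional particle brings its own jumps, and modifies the reaction rates at its own site only. Applying $\D_{i,x}$ to the equation for $u$, we thus find
\begin{equation}\label{dualeq}
(\partial_s+\LL)w_s^i+\kappa_i\Delta_Nw_s^i=-R_s^i,\qquad w^i_t(x,\eta)=\D_{i,x}G(\eta).
\end{equation}
Here $\LL$ acts on the variable $\eta$, $\Delta_N$ acts on the variable $x$, and
\[
R^i_s(x,\eta)=\sum_r\partial_i^+c_r^N(\eta(x))\left[u_s(\eta+\delta_{i,x}+\nu_r\delta_x)-u_s(\eta+\delta_{i,x})\right].
\]
By \eqref{hyp}, $\eta+\delta_{i,x}+\nu_r\delta_x$ is a configuration whenever the coefficient in front of the bracket is not zero. Dynkin's formula for $v\mapsto p^i_{v-s}*w_v^i(\cdot,\eta_v)$ gives the mild form of \eqref{dualeq}:
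\begin{equation}\label{Duhamel}
w_s^i(\cdot,\eta)=p^i_{t-s}*\E_{s,\eta}\,w_t^i(\cdot,\eta_t)+\int_s^tp^i_{v-s}*\E_{s,\eta}\,R_v^i(\cdot,\eta_v)\,dv.
\end{equation}
By \eqref{hyp} and \eqref{telescope}, we have
\begin{equation}\label{boundR}
|R_v^i(x,\eta)|\leq C\min\left(\Lambda,e^{C_0|\eta(x)|}\right)\max_j\ \max_{\|\eta'-\eta\|_1\leq J+1}|w_v^j(x,\eta')|.
\end{equation}

\paragraph{Step 2. A rough bound.} For $\delta>0$, the quantity $b(s)=\sup_{i,x,\eta}|w_s^i(x,\eta)|/(1+\delta\|\eta\|_1)$ is bounded on $[0,t]$. We have $\E_{s,\eta}\|\eta_v\|_1+J+1\leq\|\eta\|_1+C_N$, where $C_N$ does not depend on $\eta$. Therefore \eqref{Duhamel} and \eqref{boundR} imply
\[
b(s)\leq\sup|\D G|+C\Lambda(1+\delta C_N)\int_s^tb(v)\,dv.
\]
We use Gronwall's lemma and let $\delta\to0$, to get
\begin{equation}\label{rough}
\sup_{i,x,\eta}|w_s^i(x,\eta)|\leq e^{C\Lambda(t-s)}\sup|\D G|.
\end{equation}
The factor $e^{C\Lambda T}$ may be larger than any power of $N$. However, by \eqref{Lambda}, its product with $\exp(-N^\gamma)$ is negligible for every $\gamma>0$.

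\paragraph{Step 3. Recursive estimate on good configurations.} For $n\geq1$, let
\[
W_s^n(x)=\max_i\sup_{\eta\in\GG_s(n\theta)}|w_s^i(x,\eta)|.
\]
Assume $n+1\leq\theta^{-1/2}$, and let $\eta\in\GG_s(n\theta)$. Let $H$ be the event that $\eta_v\in\GG_v((n+1)\theta)$ for all $v\in[s,t]$. By Proposition~\ref{prop:Linfty}, $\PP_{s,\eta}(H^c)\leq e^{-1/\theta}$. By Step~2, the contribution of $H^c$ to each of the two expectations in \eqref{twobounds} below is at most $N^{-K}\leq\omega(x)$.

On $H$, the configuration $\eta_t$ belongs to $\GG_t(\sqrt\theta)$. By \eqref{kick}, the configurations $\eta'$ which occur in \eqref{boundR} at $\eta_v$ belong to $\GG_v((n+2)\theta)$. If $v\geq s+h$, we also have $\|P_h\eta_{v-h}\|_\infty\leq C$ on $H$, so that the Markov property and Lemma~\ref{lem:exp} give $\E_{s,\eta}[e^{C_0|\eta_v(x)|}\mathbf 1_H]\leq C$. It follows that
\begin{equation}\label{twobounds}
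\E_{s,\eta}|w_t^i(x,\eta_t)|\leq2\omega(x),\qquad\E_{s,\eta}|R_v^i(x,\eta_v)|\leq k(v-s)W_v^{n+2}(x)+\omega(x),
\end{equation}
where
\[
k(a)=C\left(1+\Lambda\mathbf 1_{a\leq h}\right).
\]
We insert \eqref{twobounds} in \eqref{Duhamel}, take the supremum over $i$ and $\eta$, and use Young's inequality for convolutions:
\begin{equation}\label{Volterra}
\|W_s^n\|_2\leq C\|\omega\|_2+q\int_s^tk(v-s)\|W_v^{n+2}\|_2\,dv.
\end{equation}
Since $\Lambda h\to0$, there is a number $\lambda$, independent of $N$, such that $q\int_0^\infty k(a)e^{-\lambda a}da\leq\frac12$. The quantities $U_n=\sup_{s\leq t}e^{-\lambda(t-s)}\|W_s^n\|_2$ then satisfy
\[
U_n\leq C\|\omega\|_2+\tfrac12U_{n+2},\qquad1\leq n\leq\theta^{-1/2}-1.
\]
By \eqref{rough}, $U_n\leq N^{d+K}e^{C\Lambda T}$ for all $n$. We iterate $m=\lfloor\theta^{-1/2}/3\rfloor$ times, starting from $n=5$. As $m\geq cN^{1/80}$, the remainder $2^{-m}U_{5+2m}$ is negligible, and hence smaller than $\|\omega\|_2$. We conclude that
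\begin{equation}\label{boundW}
\sup_{s\leq t}\|W_s^5\|_2\leq C\|\omega\|_2.
\end{equation}

\paragraph{Step 4. Bound on the gradient.} Let
\[
V_s(x)=\max_i\sup_{\eta\in\GG_s(3\theta)}|\nabla_Nw_s^i(x,\eta)|.
\]
We apply $\nabla_N$ to the kernels in \eqref{Duhamel}, and use \eqref{twobounds} with $n=3$, then \eqref{heat1} and \eqref{boundW}. This gives
\[
\|V_s\|_2\leq C\|\omega\|_2\left[(t-s+N^{-2})^{-1/2}+\int_0^Ta^{-1/2}(1+k(a))\,da\right].
\]
The integral is at most $C(1+\Lambda\sqrt h)\leq C$, so
\begin{equation}\label{boundV}
\int_0^t\|V_s\|_2^2\,ds\leq C\ln N\,\|\omega\|_2^2.
\end{equation}

\paragraph{Step 5. Conclusion.} The process $u_s(\eta_s)$ is a martingale with terminal value $G(\eta_t)$. Hence
\[
\Var G(\eta_t)=\Var u_0(\eta_0)+\E\int_0^t\Gamma_s(\eta_s)\,ds,
\]
where
\[
\Gamma_s(\eta)=\sum_{i,x}\kappa_i\eta_i(x)\left|\nabla_Nw_s^i(\cdot,\eta-\delta_{i,x})(x)\right|^2+\sum_{r,x}c_r^N(\eta(x))\left|u_s(\eta+\nu_r\delta_x)-u_s(\eta)\right|^2.
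\]
By the Poincar\'e inequality \eqref{PoissonPoincare}, $\Var u_0(\eta_0)\leq C\sum_{i,x}\E|w_0^i(x,\eta_0)|^2$. In these expectations, the contribution of $\Omega_N^c$ is negligible, by \eqref{Omega}, \eqref{rough} and the Cauchy--Schwarz inequality. On $\Omega_N$ we have $|w_0^i(x,\eta_0)|\leq W_0^5(x)$ and, by \eqref{telescope} and \eqref{kick},
\[
\Gamma_s(\eta_s)\leq C\sum_xe^{(1+C_0)|\eta_s(x)|}\left(V_s(x)^2+W_s^5(x)^2\right).
\]
The functions $V_s$ and $W_s^5$ are deterministic, so \eqref{variance} follows from \eqref{moments}, \eqref{boundW} and \eqref{boundV}.
\end{proof}

\section{Law of large numbers and fluctuations}\label{sec:limit}

\subsection{Estimate of the mean}\label{subsec:mean}

Let $\bar F_t(x)=\E F^N(\eta_t(x))$. By \eqref{Omega} and \eqref{moments}, we have $\E\, c_r^N(\eta_t(x))\leq C$, so that $\|\bar F_t\|_\infty\leq C$. By \eqref{defN},
\begin{equation}\label{mildmean}
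\rho_t^N=P_t\rho_0+\int_0^tP_{t-s}\bar F_s\,ds.
\end{equation}
In particular $\|\rho_t^N\|_\infty\leq C$.

\begin{proposition}[Local equilibrium]\label{prop:mean}
If $g$ has exponential growth, then, uniformly in $t\in[0,T]$ and $x\in\T_N^d$,
\begin{equation}\label{localeq}
\left|\E\, g^N(\eta_t(x))-\widehat g(\rho_t^N(x))\right|\preceq N^{-\min(d,2)}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
We interpolate between the two terms. For $m\in\R^q$, whose components may be negative, let
\[
g_m(n)=e^{-(m_1+\dots+m_q)}\sum_{l\in\N^q}\frac{m^l}{l!}g^N(n+l).
\]
We have
\[
\|g_m\|_\infty\leq e^{2|m|}\|g^N\|_\infty,\qquad\partial_{m_i}g_m=\partial_i^+g_m,\qquad\widehat{g_m}(m')=\widehat{g^N}(m+m'),
\]
the last identity being the binomial formula. Fix $t$ and $x$, and set
\[
m(s)=\int_s^tP_{t-v}\bar F_v(x)\,dv,\qquad\Psi_s(\eta)=S_{t-s}g_{m(s)}(x,\eta),\qquad\Psi_s^i(\eta)=S_{t-s}\partial_i^+g_{m(s)}(x,\eta).
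\]
Then $|m(s)|\leq C$, so $\|g_{m(s)}\|_\infty\preceq1$. Independent walks preserve the class of product Poisson laws. With \eqref{mildmean}, this gives
\begin{equation}\label{endpoints}
\E\Psi_0(\eta_0)=\widehat{g_{m(0)}}(P_t\rho_0(x))=\widehat{g^N}(\rho_t^N(x)),\qquad\E\Psi_t(\eta_t)=\E\, g^N(\eta_t(x)).
\end{equation}
Let $\Phi_s^i(\eta)=\sum_yp^i_{t-s}(x-y)F_i^N(\eta(y))$. Then $m_i'(s)=-\E\Phi_s^i(\eta_s)$ and, by \eqref{free},
\[
(\partial_s+\LL_0)\Psi_s=-\sum_i\E\left[\Phi_s^i(\eta_s)\right]\Psi_s^i.
\]
Let $\bar p(y)=\max_jp^j_{t-s}(x-y)$. By \eqref{heat1}, $\|\bar p\|_2^2\leq C\pi_N(t-s)$. By \eqref{free} again,
\begin{equation}\label{sensitivity}
\D_{i,y}\Psi_s=p^i_{t-s}(x-y)\Psi_s^i,\qquad|\D_{j,y}\Psi_s^i|+|\D_{j,y}\Phi_s^i|\preceq\bar p(y).
\end{equation}
Using \eqref{telescope}, we deduce that
\[
\Big|\Psi_s(\eta+\nu_r\delta_y)-\Psi_s(\eta)-\sum_i\nu_{ri}\,p^i_{t-s}(x-y)\Psi_s^i(\eta)\Big|\preceq\bar p(y)^2,
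\]
and so $|\LL_1^N\Psi_s-\sum_i\Phi_s^i\Psi_s^i|\preceq\pi_N(t-s)$. Consequently,
\[
\Big|\frac{d}{ds}\E\Psi_s(\eta_s)-\sum_i\Cov\left(\Phi_s^i(\eta_s),\Psi_s^i(\eta_s)\right)\Big|\preceq\pi_N(t-s).
\]
By \eqref{sensitivity} and Remark~\ref{rk:Poincare}, the variances of $\Phi_s^i(\eta_s)$ and $\Psi_s^i(\eta_s)$ are $\preceq\pi_N(t-s)$. The same bound therefore holds for the covariances. Since $\int_0^T\pi_N(s)ds\preceq N^{-\min(d,2)}$, the estimate \eqref{localeq} follows from \eqref{endpoints}.
\end{proof}

Let us apply Proposition~\ref{prop:mean} to the components of $F$. We obtain $\|\bar F_t-f(\rho_t^N)\|_\infty\preceq N^{-\min(d,2)}$. Comparing \eqref{mildmean} with \eqref{mildrho} and using Gronwall's lemma, we get \eqref{bias}.

Next, for $g$ with exponential growth, Remark~\ref{rk:Poincare} gives
\begin{equation}\label{varlocal}
\Var\Big(N^{-d}\sum_x\varphi(x)g^N(\eta_t(x))\Big)\preceq N^{-d}\|\varphi\|_\infty^2,
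\end{equation}
and the same bound holds with $\eta_{t,i}(x)$ in place of $g^N(\eta_t(x))$. The error in the Riemann sum of a smooth periodic function is negligible. Therefore \eqref{LLNlocal} follows from \eqref{varlocal}, \eqref{localeq}, \eqref{bias} and Section~\ref{subsec:removal}. This completes the proof of Theorem~\ref{th:LLN}.

\subsection{The Boltzmann--Gibbs principle}

Given $\varphi\colon\T_N^d\to\R^q$, we set
\[
\Xi_s(\eta)=N^{-d/2}\sum_x\varphi(x)\cdot\left[F^N(\eta(x))-f'(\rho_s(x))\eta(x)\right]
\]
and
\[
\mathcal B_t(\varphi)=\int_0^t\left(\Xi_s(\eta_s)-\E\,\Xi_s(\eta_s)\right)ds.
\]

\begin{proposition}[Boltzmann--Gibbs principle]\label{prop:BG}
We have
\begin{equation}\label{BG}
\E\sup_{0\leq t\leq T}|\mathcal B_t(\varphi)|^2\preceq\sqrt\theta\,\|\varphi\|_\infty^2.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:BG}]
We may assume $\|\varphi\|_\infty=1$. Then $|\D_{i,x}\Xi_s|\leq C\Lambda N^{-d/2}$, and Remark~\ref{rk:Poincare} gives
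\begin{equation}\label{varXi}
\Var\Xi_s(\eta_s)\preceq1.
\end{equation}
For $s\geq h$, let $G_s(\eta)=\E_{s-h,\eta}\,\Xi_s(\eta_s)$. We use \eqref{Duhamel}, \eqref{boundR} and \eqref{rough} on the interval $[s-h,s]$, with the terminal datum $\Xi_s$. Since $\Lambda h\leq1$, we get $|\D_{i,x}G_s|\leq C\Lambda N^{-d/2}$ for all configurations, and
\[
N^{d/2}\,\D_{i,x}G_s(\eta)=\sum_yp_h^i(x-y)\,\varphi(y)\cdot\left[\E_\eta\,\partial_i^+F^N(\eta_h(y))-\partial_if(\rho_s(y))\right]+O(\Lambda^2h).
\]
Let $\eta\in\GG_{s-h}(\sqrt\theta)$. By Lemma~\ref{lem:Poisson}, the expectation in the bracket is $\partial_if(P_h\eta(y))+O(\Lambda^2h)$. We also have $\|P_h\eta-\rho_s\|_\infty\leq C\sqrt\theta$. Therefore $|\D_{i,x}G_s(\eta)|\leq C\sqrt\theta N^{-d/2}$ for such $\eta$. Theorem~\ref{th:variance}, applied at time $s-h$ with a constant function $\omega$, yields
\begin{equation}\label{varG}
\Var G_s(\eta_{s-h})\leq C\theta\ln N.
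\end{equation}

The difference $\xi_s=\Xi_s(\eta_s)-G_s(\eta_{s-h})$ is centred given $\F_{s-h}$. Thus $\E\xi_s^2\leq\Var\Xi_s(\eta_s)\preceq1$, and $\E[\xi_s\xi_{s'}]=0$ when $|s-s'|\geq h$. For $s\geq h$, the integrand in $\mathcal B_t$ is
\[
\xi_s+\big(G_s(\eta_{s-h})-\E G_s(\eta_{s-h})\big).
\]
Using \eqref{varXi} on $[0,h]$ and \eqref{varG} on $[h,T]$, we obtain
\[
\sup_{t\leq T}\E|\mathcal B_t|^2\preceq h^2+h+\theta\leq3\theta.
\]
Finally, let $t_l=(l\sqrt\theta)\wedge T$ for $0\leq l\leq\lceil T/\sqrt\theta\rceil$. By the Cauchy--Schwarz inequality on each interval $[t_l,t_{l+1}]$,
\[
\E\sup_{t\leq T}|\mathcal B_t|^2\leq2\sum_l\E|\mathcal B_{t_l}|^2+2\sqrt\theta\int_0^T\Var\Xi_s(\eta_s)\,ds\preceq\sqrt\theta.\qedhere
\]
\end{proof}

\subsection{Convergence of the fluctuation field}

We can now complete the proof of Theorem~\ref{th:CLT}. The bound \eqref{bias} was obtained in Section~\ref{subsec:mean}. By Section~\ref{subsec:removal}, we may replace $\eta^N$ by $\eta$ in \eqref{defY}. Let $\dual{\mathcal M_t^N}{\varphi}=N^{-d/2}\sum_x\varphi(x)\cdot\mathcal N_t(x)$. By \eqref{defN}, we have, in the sense of distributions,
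\begin{equation}\label{eqYN}
Y_t^N=Y_0^N+\int_0^t\mathcal A_sY_s^N\,ds+\mathcal M_t^N+Z_t^N,
\end{equation}
where
\[
\dual{Z_t^N}{\varphi}=\mathcal B_t(\varphi)+\int_0^t\dual{Y_s^N}{\kappa(\Delta_N-\Delta)\varphi}\,ds.
\]

\paragraph{The error term.} By Remark~\ref{rk:Poincare}, $\E\dual{Y_s^N}{\psi}^2\leq C\ln N\|\psi\|_\infty^2$. Together with \eqref{BG}, this gives
\[
\E\sup_{t\leq T}\dual{Z_t^N}{\varphi}^2\preceq\sqrt\theta\,\|\varphi\|_{C^4}^2.
\]
Summing over the trigonometric basis, we see that $\E\sup_{t\leq T}\|Z_t^N\|_{H^{-d-5}}^2\to0$.

\paragraph{The noise.} Let $\varphi$ be smooth. The martingale $\dual{\mathcal M_t^N}{\varphi}$ has jumps $O(N^{-d/2})$, and its predictable quadratic variation is $N^{-d}\int_0^tQ(\varphi,\eta_s)ds$. We have $|\nabla_N\varphi_i|^2\to2|\nabla\varphi_i|^2$ uniformly. By \eqref{varlocal}, \eqref{localeq} and \eqref{bias}, the quadratic variation therefore converges in $L^2(\PP)$ to the right-hand side of \eqref{covM}. By polarization and the martingale central limit theorem, every finite-dimensional projection of $\mathcal M^N$ converges in law to that of $\mathcal M$.

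The same argument applies after conditioning on $\F_0$-measurable events whose probability is bounded from below. Hence these projections are asymptotically independent of those of $Y_0^N$. The latter converge to the projections of $Y_0$, by the central limit theorem for independent Poisson variables. In addition, by Doob's inequality,
\[
\E\dual{Y_0^N}{\varphi}^2+\E\sup_{t\leq T}\dual{\mathcal M_t^N}{\varphi}^2\leq C\|\varphi\|_{C^1}^2.
\]
The contribution of the high Fourier modes to the norm of $H^{-d-5}$ is thus small, uniformly in $N$. It follows that $(Y_0^N,\mathcal M^N+Z^N)$ converges in law to $(Y_0,\mathcal M)$ in $H^{-d-5}\times D([0,T];H^{-d-5})$.

\paragraph{Conclusion.} The parabolic system $\partial_ty=\mathcal A_ty$ has smooth coefficients. Its evolution operators $\mathcal U(t,s)$ are therefore bounded on every Sobolev space, uniformly for $0\leq s\leq t\leq T$. The unique solution of $y_t=y_0+\int_0^t\mathcal A_sy_sds+X_t$ is
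\[
y_t=\mathcal U(t,0)y_0+X_t+\int_0^t\mathcal U(t,s)\mathcal A_sX_s\,ds.
\]
For the topology of uniform convergence in time, the map $(y_0,X)\mapsto y$ is continuous from $H^{-d-5}$ to $H^{-d-7}$. Since $\mathcal M$ has continuous paths, \eqref{eqYN} and the continuous mapping theorem show that $Y^N$ converges in law to $Y$.

Finally, replacing $\rho^N$ by $\rho$ changes $Y_t^N$ by a measure of total variation at most $CN^{d/2}\|\rho_t^N-\rho_t\|_\infty$. By \eqref{bias}, this tends to $0$ uniformly in $t$ when $d\leq3$. Theorem~\ref{th:CLT} is proved.

\appendix

\section{Heat kernel bounds and classical inequalities}\label{sec:app}

\begin{lemma}[Discrete heat kernel]\label{lem:heat}
For $0<s\leq T+1$, we have
\begin{gather}
\|p_s^i\|_2^2\leq\|p_s^i\|_\infty\leq C\pi_N(s),\qquad\|\nabla_Np_s^i\|_1\leq C(s+N^{-2})^{-1/2},\label{heat1}\\
\|\nabla_Np_s^i\|_\infty\leq Cs^{-1/2}\pi_N(s),\qquad\|\Delta_Np_s^i\|_1\leq Cs^{-1}.\label{heat2}
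\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
By Fourier inversion, $p_s^i\leq N^{-d}\sum_{\xi\in\Z^d}e^{-cs|\xi|^2}\leq CN^{-d}s^{-d/2}$. As $p_s^i$ is a probability kernel, this gives the first bound. The kernel is the periodization of a product of $d$ kernels on $N^{-1}\Z$. Each factor is even and non-increasing on the positive half-line. The sum of the absolute values of its increments is therefore twice its value at $0$, which is at most $C(1+N^2s)^{-1/2}$. Since periodization does not increase the $\ell^1$-norm, we obtain the second bound. To get \eqref{heat2}, write $p_s^i=p_{s/2}^i*p_{s/2}^i$ and use \eqref{heat1}.
\end{proof}

The following results are used without proof.
\begin{enumerate}
\item \emph{Le Cam's inequality}, \cite{LC60}. If $X$ is a sum of independent Bernoulli variables with parameters $a_l$, then
\begin{equation}\label{LeCam}
d_{\mathrm{TV}}\Big(\mathrm{Law}(X),\mathrm{Poisson}\big(\textstyle\sum_la_l\big)\Big)\leq\sum_la_l^2.
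\end{equation}
\item \emph{Exponential martingale inequality}, \cite[Lemma~2.1]{vdG95}. Let $X$ be a martingale with $X_0=0$, jumps bounded by $b$ and predictable quadratic variation bounded by $v$. Then, for $a>0$,
\begin{equation}\label{Freedman}
\PP\Big(\sup_t|X_t|>a\Big)\leq2\exp\left(-\frac{a^2}{2(v+ab)}\right).
\end{equation}
\item \emph{Poincar\'e inequality for Poisson laws}, \cite[Chapter~18]{LP18}. If the components of $X=(X_l)$ are independent Poisson variables with means $m_l$, and $G(X)$ is square integrable, then
\begin{equation}\label{PoissonPoincare}
\Var G(X)\leq\sum_lm_l\,\E|G(X+e_l)-G(X)|^2.
\end{equation}
\item \emph{Martingale central limit theorem}, \cite[Theorem~7.1.4]{EK86}. Let $X^N$ be square integrable martingales in $\R^k$, started from $0$, whose jumps are bounded by constants tending to $0$. Assume that their predictable covariations are continuous and converge in probability, at each time, to a continuous deterministic function $\Sigma(t)$. Then $X^N$ converges in law, in the Skorokhod space, to the centred Gaussian process with independent increments and covariance $\Sigma(t)$.
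\end{enumerate}

\begin{thebibliography}{BDMPP87}

\bibitem[AT80]{AT80}
L.~Arnold and M.~Theodosopulu.
\newblock Deterministic limit of the stochastic model of chemical reactions with diffusion.
\newblock {\em Adv. in Appl. Probab.}, 12:367--379, 1980.

\bibitem[BDMP92]{BDMP92}
C.~Boldrighini, A.~De~Masi, and A.~Pellegrinotti.
\newblock Nonequilibrium fluctuations in particle systems modelling reaction-diffusion equations.
\newblock {\em Stochastic Process. Appl.}, 42:1--30, 1992.

\bibitem[BDMPP87]{BDMPP87}
C.~Boldrighini, A.~De~Masi, A.~Pellegrinotti, and E.~Presutti.
\newblock Collective phenomena in interacting particle systems.
\newblock {\em Stochastic Process. Appl.}, 25:137--152, 1987.

\bibitem[BE85]{BE85}
D.~Bakry and M.~\'Emery.
\newblock Diffusions hypercontractives.
\newblock In {\em S\'eminaire de probabilit\'es XIX}, Lecture Notes in Math. 1123, pages 177--206. Springer, 1985.

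\bibitem[Blo94]{Blo94}
D.~Blount.
\newblock Density-dependent limits for a nonlinear reaction-diffusion model.
\newblock {\em Ann. Probab.}, 22:2040--2070, 1994.

\bibitem[BR84]{BR84}
T.~Brox and H.~Rost.
\newblock Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities.
\newblock {\em Ann. Probab.}, 12:742--759, 1984.

\bibitem[DMFL86]{DMFL86}
A.~De~Masi, P.~A. Ferrari, and J.~L. Lebowitz.
\newblock Reaction-diffusion equations for interacting particle systems.
\newblock {\em J. Statist. Phys.}, 44:589--644, 1986.

\bibitem[DMP91]{DMP91}
A.~De~Masi and E.~Presutti.
\newblock {\em Mathematical methods for hydrodynamic limits}.
\newblock Lecture Notes in Math. 1501. Springer, 1991.

\bibitem[DN94]{DN94}
R.~Durrett and C.~Neuhauser.
\newblock Particle systems and reaction-diffusion equations.
\newblock {\em Ann. Probab.}, 22:289--333, 1994.

\bibitem[EK86]{EK86}
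S.~N. Ethier and T.~G. Kurtz.
\newblock {\em Markov processes: characterization and convergence}.
\newblock Wiley, 1986.

\bibitem[FMT20]{FMT20}
K.~Fellner, J.~Morgan, and B.~Q. Tang.
\newblock Global classical solutions to quadratic systems with mass control in arbitrary dimensions.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 37:281--307, 2020.

\bibitem[GJMM22]{GJMM22}
P.~Gon\c{c}alves, M.~Jara, R.~Marinho, and O.~Menezes.
\newblock CLT for NESS of a reaction-diffusion model.
\newblock arXiv:2211.04835, 2022.

\bibitem[HIMS22]{HIMS22}
M.~Heldman, S.~Isaacson, J.~Ma, and K.~Spiliopoulos.
\newblock Fluctuation analysis for particle-based stochastic reaction-diffusion models.
\newblock arXiv:2206.10819, 2022.

\bibitem[JM18]{JM18}
M.~Jara and O.~Menezes.
\newblock Non-equilibrium fluctuations for a reaction-diffusion model via relative entropy.
\newblock arXiv:1810.03418, 2018.

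\bibitem[Kot88]{Kot88}
P.~Kotelenez.
\newblock High density limit theorems for nonlinear chemical reactions with diffusion.
\newblock {\em Probab. Theory Related Fields}, 78:11--37, 1988.

\bibitem[Kur71]{Kur71}
T.~G. Kurtz.
\newblock Limit theorems for sequences of jump Markov processes approximating ordinary differential processes.
\newblock {\em J. Appl. Probab.}, 8:344--356, 1971.

\bibitem[LC60]{LC60}
L.~Le~Cam.
\newblock An approximation theorem for the Poisson binomial distribution.
\newblock {\em Pacific J. Math.}, 10:1181--1197, 1960.

\bibitem[LLN20]{LLN20}
T.~S. Lim, Y.~Lu, and J.~H. Nolen.
\newblock Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model.
\newblock {\em SIAM J. Math. Anal.}, 52:2098--2133, 2020.

\bibitem[LP18]{LP18}
G.~Last and M.~Penrose.
\newblock {\em Lectures on the Poisson process}.
\newblock Cambridge University Press, 2018.

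\bibitem[LV24]{LV24}
M.~Leocata and J.~Vovelle.
\newblock Global solutions to quadratic systems of stochastic reaction-diffusion equations in space-dimension two.
\newblock arXiv preprint, April 2024.

\bibitem[Mou96]{Mou96}
M.~Mourragui.
\newblock Comportement hydrodynamique et entropie relative des processus de sauts, de naissances et de morts.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 32:361--385, 1996.

\bibitem[MSW22]{MSW22}
A.~Montefusco, C.~Sch\"utte, and S.~Winkelmann.
\newblock A route to the hydrodynamic limit of a reaction-diffusion master equation using gradient structures.
\newblock arXiv:2201.02613, 2022.

\bibitem[NP77]{NP77}
G.~Nicolis and I.~Prigogine.
\newblock {\em Self-organization in nonequilibrium systems}.
\newblock Wiley, 1977.

\bibitem[Per00]{Per00}
A.~Perrut.
\newblock Hydrodynamic limits for a two-species reaction-diffusion process.
\newblock {\em Ann. Appl. Probab.}, 10:163--191, 2000.

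\bibitem[Pie10]{Pie10}
M.~Pierre.
\newblock Global existence in reaction-diffusion systems with control of mass: a survey.
\newblock {\em Milan J. Math.}, 78:417--455, 2010.

\bibitem[vdG95]{vdG95}
S.~van~de Geer.
\newblock Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes.
\newblock {\em Ann. Statist.}, 23:1779--1801, 1995.

\bibitem[vK81]{vK81}
N.~G. van Kampen.
\newblock {\em Stochastic processes in physics and chemistry}.
\newblock North-Holland, 1981.

\end{thebibliography}

\end{document}
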